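\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corr}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\gen}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\SHF}{\mathrm{SHF}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bfg}{\mathbf{g}}
\newcommand{\Eul}{\gamma_{\mathrm E}}

\begin{document}
\title{Homogenisation of the stochastic heat equation\\ in the critical dimension}
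\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We homogenise the multiplicative stochastic heat equation in two space dimensions, where it is scaling critical, when both the operator and the noise have a small-scale structure. For periodic media, which need not be reversible, and for random media with a finite range of dependence, we locate the critical noise strength and prove convergence to the critical stochastic heat flow in a window around it. When the noise is finer than the medium, averaging and renormalisation do not commute: the critical strength solves a nonlinear equation and is not determined by the homogenised linear problem. Both results follow from a convergence criterion that involves only two particles and requires no translation invariance. We also show that ergodicity of the medium is not sufficient.
\end{abstract}

\section{Introduction}

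Seen from far away, a finely mixed composite behaves like a homogeneous material, and a smooth source cannot tell the two apart. A rough source can. Consider a diffusion with generator
\begin{equation}\label{e:gen}
\gen=\tfrac12\,a(x):D^2+b(x)\cdot\nabla\;,
\end{equation}
where $a$ and $b$ are smooth and periodic and $a$ is uniformly elliptic. Write $\av{\cdot}$ for the average over a period and $\rho$ for the invariant density with $\av\rho=1$. Under the centering condition $\av{b\rho}=0$, the rescaled generator $\gen_\eps=\frac12a(x/\eps):D^2+\eps^{-1}b(x/\eps)\cdot\nabla$ homogenises to an operator with constant coefficients. We choose linear coordinates in which this operator is $\frac12\Delta$. Hairer and Kelly \cite{HK12} found that, in one dimension, if $\partial_tu=\gen_\eps u+\xi$ is driven by space-time white noise, then the noise in the limiting equation is $\av{\rho^2}^{1/2}\xi$. The extra factor comes from resonances between the noise and the medium.

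The interplay between homogenisation and rough noise has since been studied for equations that need renormalisation. Periodic homogenisation is known for the $P(\phi)_2$ equation \cite{CX23,HS23,CX24}, for the generalised parabolic Anderson model \cite{CFX24,HS25} and for the $\Phi^4_3$ equation \cite{HS25}. See also \cite{CS25} for coefficients that are correlated with the noise. All of these equations are subcritical. Their nonlinearity is weak at the scale of a cell, so that only finitely many terms of a perturbative expansion feel the microstructure.

This article treats a critical equation, for which every order of the expansion contributes. We consider the It\^o equation
\begin{equation}\label{e:SPDE}
du=\gen_\eps u\,dt+u\,dW_\eps\;,\qquad x\in\R^2\;,
\end{equation}
where $W_\eps$ is Brownian in time with spatial covariance $V_\eps(x,y)$. In a homogeneous medium, with $V_\eps$ equal to $\beta$ times an approximate identity of width $\delta$, there is a transition at $\beta\log\delta^{-2}=4\pi$ \cite{BC98,CSZ17}. In a window of relative width $1/|\log\delta|$ around this point, the moments converge \cite{BC98,CSZ19,GQT21}, and the solution converges to a non-Gaussian flow of random measures. This limit is the critical \emph{stochastic heat flow} $\SHF(\theta)$, $\theta\in\R$. It was constructed from directed polymers by Caravenna, Sun and Zygouras \cite{CSZ23}. Tsai \cite{Tsa24} characterised it by axioms and obtained it as the limit of the mollified equation.

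These works use translation invariance, which makes the interaction of two particles explicit. Polymers on inhomogeneous graphs have been studied at fixed temperature \cite{CoSeZe21}. However, we know of no earlier proof of convergence to the stochastic heat flow in an inhomogeneous medium, and of no homogenisation theorem for a critical singular SPDE with a non-Gaussian limit.

We begin with noise that varies on the same scale as the medium,
\begin{equation}\label{e:V1}
V_\eps(x,y)=\beta_\eps\,\eps^{-2}\Phi(x/\eps,y/\eps)\;,\qquad
\bar\Phi=\Big\langle\rho(\cdot)\int\Phi(\cdot,y)\rho(y)\,dy\Big\rangle\;,
\end{equation}
where $\Phi\ge0$ is a covariance of finite range. Here the medium may be periodic as above, or random, in divergence form and with a finite range of dependence. The precise conditions are in Assumption~\ref{ass:medium}.

\begin{thm}\label{thm:intro1}
Suppose that $\log\eps^{-2}-4\pi/(\beta_\eps\bar\Phi)\to\vartheta\in[-\infty,\infty]$. There is a deterministic constant $\theta_0$ such that, for almost every medium, the solution flow of \eqref{e:SPDE} converges in law to $\SHF(\vartheta+\theta_0)$ if $\vartheta$ is finite, to the deterministic heat flow if $\vartheta=-\infty$, and to zero if $\vartheta=+\infty$.
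\end{thm}

If the noise is $\sigma(x/\eps)$ times white noise mollified by $\varphi$ at scale $\eps$, then $\bar\Phi=\av{|\varphi\star(\sigma\rho)|^2}$. This is the constant of \cite[Cor.~4.6]{HK12}. The resonance that amplifies the noise in the linear equation therefore moves the phase transition of the multiplicative one.

In \cite{HK12} the noise is white, hence much finer than the medium. To approach that situation, let the medium be periodic, let $\sigma>0$ be smooth and periodic, and take
\begin{equation}\label{e:V2}
V_\eps(x,y)=\frac{4\pi\hat\beta_\eps}{\log\eps^{-2}}\,\sigma(x/\eps)\sigma(y/\eps)\,\delta^{-2}\Phi_0\Big(\frac{x-y}\delta\Big)\;,\qquad\delta=\eps^{1+\mu}\;,
\end{equation}
with $\mu>0$ and $\int\Phi_0=1$. The linear theory suggests replacing $\gen_\eps$ by $\frac12\Delta$ and $\sigma^2$ by $\av{\rho^2\sigma^2}$. This predicts a transition at $\hat\beta=((1+\mu)\av{\rho^2\sigma^2})^{-1}$, and the prediction is in general wrong.

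\begin{thm}\label{thm:intro2}
There is a unique $\hat\beta_c>0$ for which the denominator below is everywhere positive and
\begin{equation}\label{e:betac}
\Big\langle\frac{\hat\beta_c\,\rho^2\sigma^2}{1-\mu\hat\beta_c\,\sigma^2/\sqrt{\det a}}\Big\rangle=1\;.
\end{equation}
If $(\hat\beta_\eps-\hat\beta_c)\log\eps^{-2}\to\hat\vartheta$, then the conclusion of Theorem~\ref{thm:intro1} holds, with $\vartheta$ a fixed positive multiple of $\hat\vartheta$ and a different constant $\theta_0$.
\end{thm}

\begin{rmk}
Between the scales $\delta$ and $\eps$, the coupling constant is renormalised separately at each point of the cell, according to the local diffusivity. It is this renormalised coupling that is then averaged against $\rho^2$. Already for $\gen=\frac12\Delta$, Jensen's inequality shows that $\hat\beta_c$ is strictly smaller than the prediction unless $\sigma$ is constant. As $\mu\to\infty$, one has $\mu\hat\beta_c\to\min(\sqrt{\det a}/\sigma^2)$, so that the threshold is set by the worst point of the cell. Theorem~\ref{thm:fine} below allows $\delta$ to vanish arbitrarily fast.
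\end{rmk}

\begin{rmk}
Smoothness matters in Theorem~\ref{thm:intro2}. If $\sigma^2/\sqrt{\det a}$ had a conical maximum, then \eqref{e:betac} would have no solution for large $\mu$, and we do not know what the limit would be. Quantitative mixing matters in Theorem~\ref{thm:intro1}: Proposition~\ref{prop:counter} gives an ergodic medium with no deterministic critical window.
\end{rmk}

Both theorems are deduced from a general criterion, Theorem~\ref{thm:criterion}. It asks for an approximate ground state of the two-particle problem, and it uses neither periodicity nor reversibility. We take from \cite{DFT94,DR04,GQT21} the expansion of the moments according to which pair of particles is interacting, and from \cite{Tsa24} the characterisation of the limit. The new step concerns the repeated collisions of a single pair, which can no longer be summed by Fourier transform. A ground state representation turns their sum into the resolvent of a jump process, whose Dirichlet form controls a logarithm of a derivative. This small amount of regularity is enough to average out the microstructure. It also absorbs the rare bad regions of a random medium, through a dyadic form of the logarithmic Sobolev inequality.

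Section~\ref{s:form} sets up the equation and lists the assumptions. Section~\ref{s:prelim} contains the estimates on the moments. The convergence results are stated precisely and proved in Section~\ref{s:conv}.

\section{Formulation of the SPDE and some notation}\label{s:form}

We write $p_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$ and $\Eul$ for Euler's constant. The space $\mathcal M_+$ of locally finite measures on $\R^2\times\R^2$ carries the vague topology. Constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, never depend on $\eps$.

\subsection{Formulation of the equation}

For the general criterion, $\gen_\eps$ is any family of generators with the following properties.

\begin{ass}\label{ass:diff}
The operator $\gen_\eps$ generates a conservative diffusion $X$ on $\R^2$, with invariant density $\rho_\eps\asymp1$ and transition density $k^\eps_t(x,y)\rho_\eps(y)$, where
\begin{equation}\label{e:aronson}
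C^{-1}p_{t/C}(x-y)\le k_t^\eps(x,y)\le Cp_{Ct}(x-y)\qquad\text{for all }t>0\;.
\end{equation}
As $\eps\to0$, $\rho_\eps\to1$ weakly and $k_t^\eps(x,y)\to p_t(x-y)$ locally uniformly on $(0,\infty)\times\R^4$.
\end{ass}

The dual diffusion, with kernel $k_t^\eps(y,x)$, then satisfies the same assumption. Objects built from it carry a star. The covariance $V_\eps$ is always bounded and nonnegative. The solution of \eqref{e:SPDE} started from $g$ at time $s$ is
\begin{equation}\label{e:FK}
u(t,x)=\mathbf E_x\Big[g(X_{t-s})\exp\Big(\int_s^tW_\eps(dr,X_{t-r})-\frac12\int_0^{t-s}V_\eps(X_r,X_r)\,dr\Big)\Big]\;,
\end{equation}
where $\mathbf E$ averages over $X$ only. The symbol $\E$ averages over the noise, the medium being fixed. The \emph{solution flow} is the family of random measures $Z^\eps_{s,t}\in\mathcal M_+$ defined by
\begin{equation}\label{e:Z}
Z^\eps_{s,t}(g\otimes f)=\int f(x)\,u(t,x)\,\rho_\eps(x)\,dx\;.
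\end{equation}
By the Markov property and time reversal, for $s\le t\le r$,
\begin{equation}\label{e:split}
Z^\eps_{s,r}(g\otimes f)=\int u(t,x)\,v(x)\,\rho_\eps(x)\,dx\;.
\end{equation}
Here $v$ is given by the analogue of \eqref{e:FK} for the dual diffusion, the function $f$ and the noise on $[t,r]$. In particular, $v$ is independent of $u(t)$.

\subsection{The stochastic heat flow}

Fix $n\ge1$ and write $z=(x_1,\dots,x_n)\in\R^{2n}$. For a pair $\alpha=\{i<j\}$, let $\Pi_\alpha=\{x_i=x_j\}$. We identify it with $\R^{2n-2}$ by deleting $x_j$ and give it the corresponding Lebesgue measure. Set also $\Pi_\emptyset=\R^{2n}$. For $\lambda>0$, let $\bar G_{\alpha\alpha'}\colon L^2(\Pi_{\alpha'})\to L^2(\Pi_\alpha)$ have kernel $\int_0^\infty e^{-\lambda t}p_t^{\otimes n}(z-z')\,dt$, and define on $L^2(\Pi_\alpha)$
\[
\bar T_\alpha=\frac{4\pi}{\log(\lambda+\omega_\alpha)-\theta}\;,\qquad\omega_\alpha=-\tfrac14\Delta_{x_i}-\tfrac12\sum_{l\notin\alpha}\Delta_{x_l}\;.
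\]
By \cite{DR04,GQT21}, there is a strongly continuous self-adjoint semigroup $\bar Q_t$ on $L^2(\R^{2n})$ whose resolvent, for large $\lambda$, is
\begin{equation}\label{e:Rbar}
\bar R=\bar G_{\emptyset\emptyset}+\sum_{m\ge1}\sum_{\alpha_1,\dots,\alpha_m}\bar G_{\emptyset\alpha_1}\bar T_{\alpha_1}\bar G_{\alpha_1\alpha_2}\cdots\bar T_{\alpha_m}\bar G_{\alpha_m\emptyset}\;.
\end{equation}
The inner sum runs over sequences of pairs in which consecutive terms differ.

\begin{thm}[Tsai \cite{Tsa24}]\label{thm:tsai}
For each $\theta\in\R$ there is a continuous $\mathcal M_+$-valued process $(Z_{s,t})_{s\le t}$, unique in law and called $\SHF(\theta)$, with the following properties.
\begin{enumerate}
\item[(a)] For $t_0<\dots<t_m$, the measures $Z_{t_{l-1},t_l}$ are independent.
\item[(b)] For $n\le4$, $\E\prod_{l=1}^nZ_{s,t}(g_l\otimes f_l)=\int(\otimes_lf_l)\,\bar Q_{t-s}(\otimes_lg_l)\,dz$.
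\item[(c)] For $s<t<r$ and any compactly supported approximate identity $\varphi_\ell$, the measure $\int_{y,y'}Z_{s,t}(dx,dy)\varphi_\ell(y'-y)Z_{t,r}(dy',dx')$ converges vaguely in probability to $Z_{s,r}(dx,dx')$ as $\ell\to0$.
\end{enumerate}
\end{thm}

\subsection{Assumptions on the noise and the medium}

Let $\nu_\eps=\fn_\eps(x,y)\rho_\eps(x)\rho_\eps(y)\,dx\,dy$ be a measure on $\R^4$, and suppose that $V_\eps=\eta_\eps\fn_\eps$ for some function $\eta_\eps$. On $\{\fn_\eps>0\}$, set
\begin{equation}\label{e:w}
w_\eps(x,y)=\frac1{\eta_\eps(x,y)}-\int_0^\infty e^{-t}\int k_t^\eps(x,x')k_t^\eps(y,y')\,\nu_\eps(dx',dy')\,dt\;.
\end{equation}
Define $w^*_\eps$ in the same way from the dual kernel, and let $U_\eps=|w_\eps|+|w_\eps^*|$. If $w_\eps$ vanished, then $1/\eta_\eps$ would be an exact ground state for two particles interacting through $V_\eps$. Our criterion asks for much less. Let $\bar\nu$ be the image of Lebesgue measure under $x\mapsto(x,x)$.

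\begin{ass}\label{ass:crit}
There are $\delta=\delta_\eps\to0$, $\theta\in\R$ and a factorisation $V_\eps=\eta_\eps\fn_\eps$, with $0<\inf\eta_\eps\le\sup\eta_\eps\le C$, such that the following hold.
\begin{enumerate}
\item[(i)] $C^{-1}\delta^{-2}\one_{|x-y|\le\delta/C}\le\fn_\eps\le C\delta^{-2}\one_{|x-y|\le C\delta}$.
\item[(ii)] $\nu_\eps\to\bar\nu$ and $w_\eps\nu_\eps\to-\frac\theta{4\pi}\bar\nu$ vaguely.
\item[(iii)] For each $p$ there is $C_p$ such that, for every unit square $S$ of the integer grid,
\[
\limsup_{\eps\to0}\int_{S\times\R^2}e^{pU_\eps}\,d\nu_\eps\le C_p\;,\qquad\sup_{S\times\R^2}U_\eps=o(|\log\delta|)\;.
\]
\end{enumerate}
\end{ass}

For Theorem~\ref{thm:intro1}, $\gen_\eps$ is the diffusive rescaling of a generator $\gen$ with invariant density $\rho$ and kernel $\sk_t$. Thus $\rho_\eps=\rho(\cdot/\eps)$ and $k_t^\eps(x,y)=\eps^{-2}\sk_{t/\eps^2}(x/\eps,y/\eps)$. For random media, $\av\cdot$ includes the expectation.

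\begin{ass}\label{ass:medium}
The pair $(\gen,\Phi)$ is stationary and ergodic under the translations of a lattice, and $\av\rho=1$. With deterministic constants, $\rho\asymp1$, the kernel $\sk$ satisfies \eqref{e:aronson}, and $C^{-1}\one_{|x-y|\le1/C}\le\Phi\le C\one_{|x-y|\le C}$. There are $\kappa\in(0,1]$ and a stationary field $\CX\ge1$, constant on cells and with all moments finite, such that for $r\ge\CX(x)$ and all $y$,
\[
|\sk_{r^2}(x,y)-p_{r^2}(x-y)|+|\sk_{r^2}(y,x)-p_{r^2}(x-y)|\le r^{-2-\kappa}\;,\qquad
\Big|\frac1{\pi r^2}\int_{B_r(x)}\phi-\bar\Phi\Big|\le r^{-\kappa}\;.
\]
Here $\phi(x)=\rho(x)\int\Phi(x,y)\rho(y)\,dy$, so that $\bar\Phi=\av\phi$.
\end{ass}

\begin{rmk}\label{rmk:examples}
The conditions on $\sk$ and $\phi$ hold in the two cases announced in the introduction.

Let first $\gen$ be given by \eqref{e:gen} with $\av{b\rho}=0$, and let $\Phi$ be periodic. The field $\rho b-\frac12\nabla\cdot(\rho a)$ is divergence free with mean zero. Hence $\gen=\frac1{2\rho}\nabla\cdot A\nabla$, where $A$ is $\rho a$ plus a periodic antisymmetric matrix. By \cite{Mos65}, a diffeomorphism that differs from the identity by a periodic map transforms $\rho$ into $1$. The bounds \eqref{e:aronson} are then those of \cite{Aro67}, and \cite{GS20} gives
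\begin{equation}\label{e:LLT}
|\sk_t(x,y)-p_t(x-y)|\lesssim t^{-3/2}\qquad\text{for }t\ge1\;.
\end{equation}
So $\CX$ can be taken constant.

Let next $\gen=\frac12\nabla\cdot A\nabla$ with $A$ symmetric, measurable and uniformly elliptic, and let $(A,\Phi)$ be stationary with a finite range of dependence. By \cite[Ch.~8]{AKM19}, the bound on $\sk$ holds at a given $x$ once $r$ exceeds a random variable with stretched exponential tails. Nash's H\"older estimate extends it to the cell of $x$, with a smaller $\kappa$. The bound on $\phi$ follows from Hoeffding's inequality.
\end{rmk}

\section{Preliminary results}\label{s:prelim}

In this section Assumptions~\ref{ass:diff} and~\ref{ass:crit} are in force, and we mostly omit $\eps$ from the notation. Section~\ref{ss:diff} sets up the expansion of the moments. Section~\ref{ss:pair} analyses the collisions of one pair, and Section~\ref{ss:semi} draws the consequences for the flow. Constants may depend on the number $n$ of particles.

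By a diagonal argument, there are squares $D_\eps=[-K_\eps,K_\eps]^2$, with integers $K_\eps\to\infty$, such that (iii) holds uniformly over $S\subset D_\eps$, with $2C_p$ in place of $C_p$. \emph{Throughout this section the noise is multiplied by $\one_{D_\eps}$.} If (iii) holds uniformly over all squares, we take $D_\eps=\R^2$.

\subsection{Properties of the diffusion}\label{ss:diff}

Write $k_t(z,z')=\prod_lk_t^\eps(x_l,x_l')$, let $P_t$ be the semigroup of $n$ independent diffusions, and set $\chi(z)=e^{-\sum_l|x_l|}$. Standard consequences of \eqref{e:aronson} are that $P_t\chi\asymp\chi$ for bounded $t$ and that, for one particle,
\begin{equation}\label{e:exit}
\mathbf P_x\Big(\sup_{r\le t}|X_r-x|>\ell\Big)\le Ce^{-\ell^2/Ct}\;.
\end{equation}

Let $\nu_\emptyset=\rho_\eps^{\otimes n}dz$. For $\alpha=\{i<j\}$, let $\nu_\alpha=\fn_\eps(x_i,x_j)\nu_\emptyset$, and regard $\eta$, $w$ and $U$ as functions of $(x_i,x_j)$. By (i) and \eqref{e:aronson},
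\begin{equation}\label{e:mass}
\int k_t(z,z')\,\nu_\alpha(dz')\lesssim\frac1{t+\delta^2}\;,\qquad\int k_t(z,z')\,|z-z'|\,\nu_\alpha(dz')\lesssim t^{-1/2}\;.
\end{equation}
The first integral is also $\gtrsim1/t$ when $t\ge\delta^2$ and $z\in\operatorname{supp}\nu_\alpha$. The same bounds hold for the dual kernel.

Let $H_\emptyset=L^2(\nu_\emptyset)$. Let $H_\alpha\subset L^2(\nu_\alpha)$ consist of the functions that vanish unless $x_i,x_j\in D_\eps$. For $\lambda\ge1$, define $G_{\alpha\alpha'}\colon H_{\alpha'}\to H_\alpha$ by
\[
G_{\alpha\alpha'}\psi(z)=\int G(z,z')\psi(z')\,\nu_{\alpha'}(dz')\;,\qquad G(z,z')=\int_0^\infty e^{-\lambda t}k_t(z,z')\,dt\;,
\]
followed by restriction. By \eqref{e:FK}, solutions started from $g_1,\dots,g_n$ at time $s$ satisfy $\E\prod_lu_l(t,x_l)=Q_{t-s}(\otimes_lg_l)(z)$. Here $Q$ is the Feynman--Kac semigroup of $P$ with potential $\sum_{i<j}V_\eps(x_i,x_j)\one_{x_i,x_j\in D_\eps}$. We expand $Q$ in powers of the potential and group consecutive interactions of the same pair. For $R=\int_0^\infty e^{-\lambda t}Q_t\,dt$, this gives
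\begin{equation}\label{e:R}
R=G_{\emptyset\emptyset}+\sum_{m\ge1}\sum_{\alpha_1,\dots,\alpha_m}G_{\emptyset\alpha_1}T_{\alpha_1}G_{\alpha_1\alpha_2}\cdots T_{\alpha_m}G_{\alpha_m\emptyset}\;,\qquad T_\alpha=\sum_{l\ge0}\eta\,(G_{\alpha\alpha}\eta)^l\;,
\end{equation}
with the same sum as in \eqref{e:Rbar}. All kernels are nonnegative, which justifies the rearrangement.

The following bound is essentially known \cite{DFT94,GQT21,CSZ23}. We include a short proof.

\begin{lemma}\label{lem:off}
For a pair $\alpha$, the kernel $k_t$ has norm $\lesssim t^{-1/2}$ as an operator between $H_\alpha$ and $H_\emptyset$, in either direction. If $\alpha\ne\alpha'$, then $\norm{G_{\alpha\alpha'}}\le C$ uniformly in $\lambda\ge1$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{e:mass} and Schur's test. It implies the second when one of the indices is $\emptyset$.

Now let $\alpha\neq\alpha'$ be pairs and set $d_\alpha(z)=|x_i-x_j|+\delta$. The differences associated with $\alpha$ and $\alpha'$ can be taken as two of $n$ planar coordinates on $\R^{2n}$. Integrating in these coordinates gives
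\[
\int_{B_r(z)}d_\alpha^{-1}\,d\nu_{\alpha'}\lesssim r^{2n-2}\frac{r^2}{(r+\delta)^3}\;.
\]
The integral vanishes if $d_{\alpha'}(z)\ge C(r+\delta)$. Since $G(z,z')\lesssim|z-z'|^{2-2n}$, summing over dyadic $r$ yields
\[
\int G(z,z')\,d_\alpha(z')^{-1}\,\nu_{\alpha'}(dz')\lesssim d_{\alpha'}(z)^{-1}\;.
\]
The same holds for the transposed kernel with $\alpha$ and $\alpha'$ exchanged, and Schur's test applies.
\end{proof}

\subsection{Collisions of a single pair}\label{ss:pair}

Fix $\alpha=\{i<j\}$ and let $A=\eta^{-1}-G_{\alpha\alpha}$, acting on $H_\alpha$. By \eqref{e:mass}, $A$ is bounded for each $\eps$. For $m\ge0$, partition $\operatorname{supp}\nu_\alpha$ into \emph{cells} according to the dyadic cube of side $2^{-m}$ that contains $(x_l)_{l\ne j}$. Let $E_m$ be the conditional expectation in $L^2(\nu_\alpha)$ with respect to this partition, and let $J=\lfloor\log_2\delta^{-1}\rfloor$. Each cell has measure $\asymp2^{-(2n-2)m}$. For $m\le J$, its diameter is $\lesssim2^{-m}$.

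\begin{prop}\label{prop:coercive}
There are $c>0$ and $\lambda_0$ such that, for each $\lambda\ge\lambda_0$, all sufficiently small $\eps$ and all real $\psi\in H_\alpha$,
\begin{equation}\label{e:coercive}
\int\psi\,A\psi\,d\nu_\alpha\ge c\Big(\log\lambda\,\norm\psi^2+\sum_{m=0}^J\norm{\psi-E_m\psi}^2\Big)\;.
\end{equation}
Moreover, $T_\alpha=A^{-1}$ and $\norm{T_\alpha}\le(c\log\lambda)^{-1}$.
\end{prop}

\begin{proof}
In the integral of $k_t$ against $\nu_\alpha$, each particle outside $\alpha$ contributes a factor $1$, whichever argument is integrated. Expanding the square and using \eqref{e:w}, we obtain the ground state representation
\begin{equation}\label{e:gs}
\int\psi\,A\psi\,d\nu_\alpha=\frac12\iint G(z,z')\big(\psi(z)-\psi(z')\big)^2\,d\nu_\alpha\,d\nu_\alpha+\frac12\int(w+w^*+q+q^*)\,\psi^2\,d\nu_\alpha\;,
\end{equation}
where
\[
q(z)=\int_0^\infty(e^{-t}-e^{-\lambda t})\int k_t(z,z')\,\nu_\alpha(dz')\,dt\;.
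\]
For large $\lambda$ and $\delta^2\le1/\lambda$, the lower bound stated after \eqref{e:mass} gives $q,q^*\gtrsim\log\lambda$.

Suppose that $4^m\ge\lambda$ and $m\le J$. By the lower bound in \eqref{e:aronson}, the times $t\in[4^{-m},4^{1-m}]$ contribute at least $c\,2^{(2n-2)m}$ to $G(z,z')$ whenever $z$ and $z'$ lie in the same cell of level $m$. They therefore contribute at least $c\norm{\psi-E_m\psi}^2$ to \eqref{e:gs}. There are $O(\log\lambda)$ levels with $4^m<\lambda$, and for these we use $\norm{\psi-E_m\psi}\le\norm\psi$. This proves \eqref{e:coercive} up to a term $-\int U\psi^2d\nu_\alpha$ on the right, with a constant $c$ that does not depend on $\lambda$.

To absorb this term, set $U=0$ unless $x_i,x_j\in D_\eps$, and fix $p$. For $0\le s\le\sup U$, let $m=\lfloor ps/4\rfloor$. By (iii), $m\le J$ when $\eps$ is small. Also by (iii), the set $\{U>s\}$ fills a fraction at most $CC_p4^me^{-ps}\le CC_pe^{-ps/2}$ of each cell of level $m$. Since $E_m\psi$ is constant on cells,
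\[
\norm{\one_{U>s}\psi}^2\le2\norm{\psi-E_m\psi}^2+CC_pe^{-ps/2}\norm\psi^2\;.
\]
Integrating over $s$, we get
\[
\int U\psi^2\,d\nu_\alpha\le\frac8p\sum_{m=0}^J\norm{\psi-E_m\psi}^2+C_p'\norm\psi^2\;.
\]
Choosing first $p$ and then $\lambda_0$ large proves \eqref{e:coercive}. Hence $A$ is invertible, with the stated bound on its inverse.

Finally, the operator $\eta^{1/2}G_{\alpha\alpha}\eta^{1/2}$ has a nonnegative kernel, so its numerical radius can be computed on nonnegative functions. By \eqref{e:coercive}, it is at most $1-c\inf\eta<1$. The same then holds for the spectral radius, and the series defining $T_\alpha$ converges to $A^{-1}$.
\end{proof}

By (ii), $\nu_\alpha$ converges vaguely to Lebesgue measure on $\Pi_\alpha$. For $f_\eps\in H_\alpha$ and $f\in L^2(\Pi_\alpha)$, we write $f_\eps\rightharpoonup f$ if $\norm{f_\eps}$ is bounded and $f_\eps\nu_\alpha$ converges vaguely to the measure with density $f$ on $\Pi_\alpha$. Every bounded sequence has a subsequence that converges in this sense. Moreover, one can pass to the limit in $\int f_\eps\phi_\eps\,d\nu_\alpha$ whenever $|\phi_\eps(z)|\lesssim e^{-c|z|}$ and $\phi_\eps$ converges locally uniformly to a continuous function.

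\begin{lemma}\label{lem:conv}
Let $\lambda\ge\lambda_0$ and $\lambda>e^\theta$. If $f_\eps\rightharpoonup f$ in $H_\alpha$, then $T_\alpha^*f_\eps\rightharpoonup\bar T_\alpha f$. Moreover, $G_{\alpha\alpha'}^*f_\eps\rightharpoonup\bar G^*_{\alpha\alpha'}f$ unless $\alpha$ and $\alpha'$ are the same pair.
\end{lemma}

\begin{proof}
Let $\psi_\eps=T_\alpha^*f_\eps$, and pass to a subsequence along which $\psi_\eps\rightharpoonup\psi$. Since $\norm{\psi_\eps-E_m\psi_\eps}$ decreases in $m$, \eqref{e:coercive} gives
\begin{equation}\label{e:compact}
\norm{\psi_\eps-E_m\psi_\eps}^2\lesssim(m+1)^{-1}\qquad\text{for }m\le J\;.
\end{equation}
For $\phi\in C_c^\infty(\R^{2n})$ and small $\eps$, we have $\int f_\eps\phi\,d\nu_\alpha=\int\psi_\eps A\phi\,d\nu_\alpha$, and
\[
A\phi(z)=w\phi(z)+\int_0^\infty\!\!\int k_t(z,z')\big(e^{-t}\phi(z)-e^{-\lambda t}\phi(z')\big)\,\nu_\alpha(dz')\,dt\;.
\]
By \eqref{e:mass}, the times $t\le\tau$ contribute $O(\sqrt\tau)$ to the last term. That term decays exponentially in $z$, uniformly in $\eps$. Its part with $t\ge\tau$ converges locally uniformly, by Assumption~\ref{ass:diff}. Since $p_t^2=(4\pi t)^{-1}p_{t/2}$, its limit on $\Pi_\alpha$ is
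\[
\int_0^\infty\frac{e^{-t}-e^{-t(\lambda+\omega_\alpha)}}{4\pi t}\,\phi\;dt=\frac1{4\pi}\log(\lambda+\omega_\alpha)\phi\;.
\]

It remains to treat $\int\psi_\eps w\phi\,d\nu_\alpha$. By (iii), $\norm{w\phi}$ is bounded. By \eqref{e:compact}, we may therefore replace $\psi_\eps$ by $E_m\psi_\eps$ at a cost $O(m^{-1/2})$. For fixed $m$, the value of $E_m\psi_\eps$ on each cell converges to the corresponding average of $\psi$. Using (ii) and then letting $m\to\infty$, we find the limit $-\frac\theta{4\pi}\int\psi\phi$. Thus $(\log(\lambda+\omega_\alpha)-\theta)\psi=4\pi f$ in the sense of distributions. Since $\psi\in L^2$, this identifies $\psi=\bar T_\alpha f$.

For the second claim, by Lemma~\ref{lem:off} it suffices to pass to the limit in $\int f_\eps\,G_{\alpha\alpha'}\phi\,d\nu_\alpha$ for $\phi$ in a dense class. We take $\phi\in C_c^\infty$, supported away from $\Pi_\alpha$ if both indices are pairs. The times $t\le\tau$ contribute to $G_{\alpha\alpha'}\phi$ a term whose norm vanishes as $\tau\to0$, uniformly in small $\eps$. This follows from the bound $t^{-1/2}$ in Lemma~\ref{lem:off} if one index is $\emptyset$, and from the separation of the supports otherwise. The contribution of $t\ge\tau$ converges locally uniformly and decays exponentially.
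\end{proof}

\subsection{Estimating the semigroup}\label{ss:semi}

By Lemma~\ref{lem:off} and Proposition~\ref{prop:coercive}, the terms of order $m$ in \eqref{e:R} have total norm at most $C(C/\log\lambda)^m$. There is therefore $\lambda_n$ such that the series is geometrically dominated for each $\lambda\ge\lambda_n$ and small $\eps$. Applying Lemma~\ref{lem:conv} to one factor after the other, we obtain
\begin{equation}\label{e:resolvent}
\lim_{\eps\to0}\int\bff\,R\bfg\,d\nu_\emptyset=\int\bff\,\bar R\bfg\,dz\qquad\text{for all }\lambda\ge\lambda_n\text{ and }\bff,\bfg\in C_c(\R^{2n})\;.
\end{equation}
Positivity converts these bounds on the resolvent into bounds at a fixed time.

\begin{lemma}\label{lem:fixed}
Let $|\bfg|\lesssim\chi$. For small $\eps$, $\norm{Q_t\bfg}_{L^2}$ is bounded, uniformly over bounded $t$. For fixed $t>0$, every sequence $\eps\to0$ has a subsequence along which $Q_t\bfg$ converges in $L^2_{\mathrm{loc}}$. The same holds for $Q_t^*$.
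\end{lemma}

\begin{proof}
Take $\lambda=\lambda_n$. For $s\le1$ we have $\chi\lesssim P_s\chi\le Q_s\chi$. Hence, for bounded $t$,
\[
|Q_t\bfg|\lesssim\int_0^1Q_{t+s}\chi\,ds\lesssim R\chi
\]
pointwise, which gives the first claim. The function $\eta R\chi$ is also bounded in $H_\alpha$. Indeed, it is obtained from \eqref{e:R} by keeping the terms with $\alpha_1=\alpha$ and deleting their first factor $G_{\emptyset\alpha}$.

Duhamel's formula reads
\[
Q_t\bfg=P_t\bfg+\sum_\alpha\int_0^t\!\int k_r(\cdot,z')\,\Theta_\alpha(t-r,z')\,\nu_\alpha(dz')\,dr\;,
\]
where $\Theta_\alpha(s)=\eta\one_{x_i,x_j\in D_\eps}Q_s\bfg$ is, as we just saw, bounded in $H_\alpha$. By Lemma~\ref{lem:off}, the times $r\le\tau$ contribute $O(\sqrt\tau)$ in $L^2$. In the remaining terms, we can replace the kernel by $p^{\otimes n}$ with an error that vanishes locally uniformly. The resulting functions are uniformly smooth, which proves compactness. The adjoint of \eqref{e:R} obeys the same bounds, so the argument applies to $Q^*$.
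\end{proof}

Since $n$ is arbitrary, all moments of $Z^\eps_{s,t}(\chi\otimes\chi)$ stay bounded as $\eps\to0$, uniformly over bounded $t-s$.

\begin{lemma}\label{lem:incr}
Let $f,g\in C_c^\infty(\R^2)$ and let $n$ be even. For small $\eps$ and times in a bounded set,
\[
\norm{Z^\eps_{s,t}(g\otimes f)-Z^\eps_{s',t'}(g\otimes f)}_{L^n(\mathbb P)}\lesssim\big(|s-s'|+|t-t'|\big)^{1/8}\;.
\]
\end{lemma}

\begin{proof}
By duality we may take $s'=s$ and $t'=t+\tau$ with $0<\tau\le1$. We may also assume that $f,g\ge0$. Write $Z^\eps_{s,t+\tau}(g\otimes f)=\int u(t)v\rho_\eps$ as in \eqref{e:split}. Then $\E v=P_\tau^*f$, and $|P_\tau^*f-f|\lesssim\sqrt\tau\,\chi$. It therefore remains to bound
\[
M=\int u(t)\,(v-\E v)\,\rho_\eps\,dx\;.
\]

Suppose first that $\tau\le\delta^4$. In the mild formulation, $M$ is the integral of $u(r)\rho_\eps P^*_{t+\tau-r}f$ against the noise over $r\in[t,t+\tau]$. Since $V_\eps\lesssim\delta^{-2}$, its quadratic variation is $\lesssim\delta^{-2}\int_t^{t+\tau}(\int\chi u(r))^2dr$. The Burkholder--Davis--Gundy inequality gives $\norm M_{L^n}\lesssim\sqrt\tau/\delta\le\tau^{1/4}$.

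Suppose now that $\ell:=\tau^{1/4}\ge\delta$. Split $v=v'+v''$, where $v'(x)$ is the contribution of the paths that stay within distance $\ell$ of $x$, and split $M=M'+M''$ accordingly. By \eqref{e:exit}, $\E|M''|\lesssim e^{-c/\sqrt\tau}$. Since $0\le v''\le v$, all moments of $M''$ are bounded. By interpolation, $\norm{M''}_{L^n}\lesssim\tau$.

The field $v'$ has range of dependence $\lesssim\ell$. Hence $\E\prod_l(v'-\E v')(x_l)$ vanishes unless each $x_l$ is within $C\ell$ of another one. Since $V_\eps\ge0$, it is bounded in absolute value by $2^n\E\prod_lv'(x_l)$. The endpoints of the contributing paths lie in the set $\mathcal C$ of configurations in $(\operatorname{supp}f)^n$ in which each point is within $C'\ell$ of another. Such a configuration has at most $n/2$ clusters, so that $|\mathcal C|\lesssim\ell^n$. By independence, the semigroup property and Lemma~\ref{lem:fixed},
\[
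\E(M')^n\lesssim\int\big(Q_{t-s}g^{\otimes n}\big)\,Q_\tau^*\one_{\mathcal C}\,d\nu_\emptyset=\int_{\mathcal C}Q_{t+\tau-s}g^{\otimes n}\,d\nu_\emptyset\lesssim|\mathcal C|^{1/2}\lesssim\tau^{n/8}\;.\qedhere
\]
\end{proof}

\section{Convergence results}\label{s:conv}

We now return to the original noise. We first state all the results and then prove them.

\begin{thm}\label{thm:criterion}
Under Assumptions~\ref{ass:diff} and~\ref{ass:crit}, the finite-dimensional distributions of $(Z^\eps_{s,t})_{s\le t}$ converge to those of $\SHF(\theta)$. This remains true if the weight $\rho_\eps$ is removed from \eqref{e:Z}.

If (iii) holds uniformly over all squares, then $Z^\eps$ converges in law in $C(\{s\le t\},\mathcal M_+)$, and all moments converge.
\end{thm}

To describe the constant in Theorem~\ref{thm:intro1}, set, for $|x-y|\le C$,
\[
\Gamma_t(x,y)=\frac1{\bar\Phi}\iint\sk_t(x,x')\sk_t(y,y')\Phi(x',y')\rho(x')\rho(y')\,dx'dy'\;,\qquad
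H=\int_0^\infty\Big(\Gamma_t-\frac{\one_{t>1}}{4\pi t}\Big)dt\;.
\]

\begin{thm}\label{thm:medium}
Let Assumption~\ref{ass:medium} hold, let $V_\eps$ be given by \eqref{e:V1}, and suppose that $\log\eps^{-2}-4\pi/(\beta_\eps\bar\Phi)\to\vartheta\in\R$. For almost every medium, $Z^\eps$ converges to $\SHF(\vartheta+\theta_0)$ in finite-dimensional distributions, where
\[
\theta_0=-\Eul+\frac{4\pi}{\bar\Phi}\Big\langle\rho(\cdot)\int H(\cdot,y)\Phi(\cdot,y)\rho(y)\,dy\Big\rangle\;.
\]
If the medium is periodic, the stronger conclusion of Theorem~\ref{thm:criterion} holds.
\end{thm}

For noise that is finer than the medium, let $\gen$ be given by \eqref{e:gen} with $\av{b\rho}=0$. Let $\Phi_0\ge0$ be a smooth, compactly supported, positive definite function of integral one. Let $\sigma_\eps$ be positive, smooth and periodic, and take
\[
V_\eps(x,y)=\sigma_\eps(x/\eps)\,\sigma_\eps(y/\eps)\,\delta^{-2}\Phi_0\big((x-y)/\delta\big)\;,\qquad0<\delta\le\eps/\log^2\eps\;.
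\]
With $\varsigma=\delta/\eps$, define the \emph{renormalised coupling} $\fg_\eps$ by
\begin{equation}\label{e:g}
\frac1{\fg_\eps(x)}=\frac1{\sigma_\eps^2(x)}-\frac{\log\varsigma^{-2}}{4\pi\sqrt{\det a(x)}}\;.
\end{equation}

\begin{thm}\label{thm:fine}
Suppose that $\frac1{4\pi}\fg_\eps\log\eps^{-2}$ converges in $C^1$ to a strictly positive function $h$, and that
\[
\log\eps^{-2}-\frac{4\pi}{\av{\rho^2\fg_\eps}}\to\vartheta\in\R\;.
\]
Then $Z^\eps$ converges to $\SHF(\vartheta+\theta_0)$ in the stronger sense of Theorem~\ref{thm:criterion}. The constant $\theta_0$ is given by \eqref{e:theta0} below and depends only on $\gen$, $\Phi_0$ and $h$.
\end{thm}

\begin{corr}\label{cor:tri}
Theorems~\ref{thm:intro1} and~\ref{thm:intro2} hold. When $\vartheta=\mp\infty$, the measure $Z^\eps_{s,t}$ converges in probability, for each $s<t$, to $p_{t-s}(x-y)\,dx\,dy$ and to $0$ respectively.
\end{corr}

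\begin{prop}\label{prop:counter}
Let $\gen=\frac12\Delta$. There is a stationary ergodic covariance $\Phi$, satisfying the two-sided bound of Assumption~\ref{ass:medium}, with the following property. There is no deterministic choice of $\beta_\eps$ in \eqref{e:V1} for which, for almost every medium, $Z^\eps$ converges in law to a stochastic heat flow.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Switching off the noise outside $D_\eps$ only changes the weights of the paths that leave $D_\eps$. By \eqref{e:exit}, it changes $Z^\eps_{s,t}(g\otimes f)$ by $o(1)$ in $L^1(\mathbb P)$. It is thus enough to prove convergence in $C(\{s\le t\},\mathcal M_+)$ for the flows considered in Section~\ref{s:prelim}. These are tight by Lemma~\ref{lem:incr} and Kolmogorov's criterion, applied to a countable dense family of test functions. Let $Z$ be a limit along some sequence. We check the three properties in Theorem~\ref{thm:tsai}, the first of which is clear.

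For (b), take any $n$ and nonnegative $f_l,g_l\in C_c^\infty$, and set $\bff=\otimes_lf_l$ and $\bfg=\otimes_lg_l$. By Lemmas~\ref{lem:fixed} and~\ref{lem:incr}, $\int\bff\,Q_{t-s}\bfg\,d\nu_\emptyset$ converges locally uniformly to $\E\prod_lZ_{s,t}(g_l\otimes f_l)$, which is a continuous function of $t-s$. For $\lambda>\lambda_n$, the Laplace transforms of these nonnegative functions converge as well, because the bound at $\lambda_n$ controls their tails. By \eqref{e:resolvent} and uniqueness of the Laplace transform, the limit is $\int\bff\,\bar Q_{t-s}\bfg\,dz$. General test functions follow by linearity and density.

For (c), fix $f,g\in C_c^\infty$ and let $S\psi=\varphi_\ell\star(\rho_\eps\psi)$. By \eqref{e:split}, the difference between $Z^\eps_{s,r}(g\otimes f)$ and the mollified product is
\[
\int\big(u(t)-Su(t)\big)\,v\,\rho_\eps\,dx\;.
\]
Insert the partition $1=\zeta+(1-\zeta)$, where $\zeta\in C_c(\R^2,[0,1])$. The part containing $1-\zeta$ has $L^1(\mathbb P)$ norm $\lesssim\int(1-\zeta)\chi^2$, uniformly in $\eps$ and small $\ell$. The other part has second moment
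\[
\int\zeta^{\otimes2}\,\big[(1-S)^{\otimes2}Q_{t-s}g^{\otimes2}\big]\,\big[Q^*_{r-t}f^{\otimes2}\big]\,d\nu_\emptyset\;.
\]
As $\eps\to0$, the operators $S$ converge strongly on $L^2_{\mathrm{loc}}$ to convolution with $\varphi_\ell$. As $\ell\to0$, the latter converges strongly to the identity. By Lemma~\ref{lem:fixed}, the second moment vanishes if we let first $\eps\to0$ and then $\ell\to0$. With the cutoff $\zeta$, the mollified product is a continuous function of the two measures. Fatou's lemma therefore transfers the estimate to $Z$, and letting $\zeta\uparrow1$ gives (c).

Hence $Z$ is $\SHF(\theta)$. Moments converge by uniform integrability. Finally, for $s<t$, the second moment of $\int f(\rho_\eps-1)u(t)\,dx$ equals $\int(f(\rho_\eps-1))^{\otimes2}Q_{t-s}g^{\otimes2}\,dz$. It vanishes by the compactness in Lemma~\ref{lem:fixed}, so the weight $\rho_\eps$ can be removed.
\end{proof}

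\begin{proof}[Proof of Theorem~\ref{thm:medium}]
Since $\CX$ has all moments, the Borel--Cantelli lemma gives, almost surely,
\begin{equation}\label{e:BC}
\sup_{|x|\le K/\eps}\log\CX(x)=o(|\log\eps|)\qquad\text{for every }K\;.
\end{equation}
Together with the ergodic theorem, this implies Assumption~\ref{ass:diff}.

We take $\delta=\eps$, $\eta_\eps=\beta_\eps\bar\Phi$ and $\fn_\eps(x,y)=\bar\Phi^{-1}\eps^{-2}\Phi(x/\eps,y/\eps)$. Then (i) holds, and $\nu_\eps\to\bar\nu$ by the ergodic theorem. By scaling,
\begin{equation}\label{e:wmicro}
w_\eps(\eps x,\eps y)=\frac1{\beta_\eps\bar\Phi}-\int_0^\infty e^{-\eps^2t}\,\Gamma_t(x,y)\,dt\;.
\end{equation}

We always have $\Gamma_t\lesssim(1+t)^{-1}$. Let $\CX_*=\CX(x)\vee\CX(y)$ and $t\ge\CX_*^2$. In the definition of $\Gamma_t$, replace one kernel at a time by $p_t$. The other kernel has bounded integral, so this costs $O(t^{-1-\kappa/2})$. Replacing $p_t(y-y')$ by $p_t(x-x')$ costs $O(t^{-3/2})$, and leaves $\bar\Phi^{-1}\int p_t(x-x')^2\phi(x')\,dx'$. Now $p_t^2$ has integral $(4\pi t)^{-1}$ and is a mixture of indicators of centred balls. The assumption on $\phi$ therefore gives
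\[
\Big|\Gamma_t(x,y)-\frac1{4\pi t}\Big|\lesssim\frac1t\Big(\frac{\CX_*^2}t\Big)^{\kappa/2}\;,\qquad\text{whence}\qquad
\int_0^\infty\Big|\Gamma_t-\frac{\one_{t>1}}{4\pi t}\Big|\,dt\lesssim1+\log\CX_*\;.
\]
Since $\int_1^\infty e^{-\eps^2t}\,dt/t=\log\eps^{-2}-\Eul+o(1)$, identity \eqref{e:wmicro} becomes
\[
w_\eps(\eps x,\eps y)=-\frac{\vartheta-\Eul}{4\pi}+o(1)-\int_0^\infty e^{-\eps^2t}\Big(\Gamma_t(x,y)-\frac{\one_{t>1}}{4\pi t}\Big)dt\;.
\]
The last integral differs from $H$ by at most $\int(1-e^{-\eps^2t})|\Gamma_t-\one_{t>1}/(4\pi t)|\,dt$. This is an integrable stationary field that decreases to $0$ with $\eps$. The ergodic theorem now gives (ii) with $\theta=\vartheta+\theta_0$.

The same bounds hold for the dual kernel, so that $U_\eps(\eps x,\eps y)\lesssim1+\log\CX_*$. Condition (iii) follows from \eqref{e:BC} and the ergodic theorem applied to the powers of $\CX$. In the periodic case, $U_\eps$ is uniformly bounded. Theorem~\ref{thm:criterion} completes the proof.
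\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fine}]
Assumption~\ref{ass:diff} holds by Remark~\ref{rmk:examples}. The hypotheses imply that $\av{\rho^2h}=1$ and that $h_\eps:=\fg_\eps/\av{\rho^2\fg_\eps}\to h$ in $C^1$. By \eqref{e:g}, $\sigma_\eps^{-2}\asymp|\log\delta|$ and $\log\sigma_\eps$ is uniformly Lipschitz. Note also that $\varsigma|\log\delta|\to0$. We choose
\[
\fn_\eps(x,y)=h_\eps(x/\eps)\,\delta^{-2}\Phi_0\big((x-y)/\delta\big)\;.
\]
Then (i) holds and $\nu_\eps\to\bar\nu$. We evaluate $w_\eps$ at $(\eps x,\eps y)$, where $y=x+\varsigma\xi$ and $\xi$ is bounded. All error terms below are uniform in $x$ and $\xi$. First,
\begin{equation}\label{e:eta}
\frac1{\eta_\eps}=\frac{h_\eps(x)}{\sigma_\eps(x)\sigma_\eps(y)}=\frac{h_\eps(x)}{\sigma_\eps^2(x)}+o(1)\;.
\end{equation}
Next, the integral in \eqref{e:w} equals $\int_0^\infty e^{-\eps^2t}\Gamma^\eps_t\,dt$. Here, with $\mathsf p_t(x,x')=\sk_t(x,x')\rho(x')$,
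\[
\Gamma_t^\eps=\iint\mathsf p_t(x,x')\,\mathsf p_t(y,y')\,h_\eps(x')\,\varsigma^{-2}\Phi_0\Big(\frac{x'-y'}\varsigma\Big)\,dx'dy'\;.
\]
For fixed $t$, this converges to $\Gamma_t^h(x)=\int\mathsf p_t(x,x')^2h(x')\,dx'$.

For $t\ge1$, we argue as in the previous proof, using \eqref{e:LLT}. This gives $\Gamma_t^\eps=m_\eps/(4\pi t)+O(t^{-3/2})$, where $m_\eps=1+O(\varsigma)$ is the mass of $\nu_\eps$ per unit area. In particular, $(m_\eps-1)\log\eps\to0$.

For $t\le1$, let $p_t^a$ be the Gaussian density with covariance $ta$. The parametrix construction \cite[Ch.~1]{Fri64} gives
\[
|\mathsf p_t(x,x')-p_t^{a(x)}(x'-x)|\lesssim\sqrt t\,p_{Ct}(x'-x)\;.
\]
Moreover, $|p_t^{a(y)}-p_t^{a(x)}|\lesssim\varsigma\,p_{Ct}$, and $h_\eps$ is uniformly Lipschitz. Freezing all coefficients at $x$, we obtain
\[
\Big|\Gamma_t^\eps-h_\eps(x)\int p_{2t}^{a(x)}\big(\varsigma(\xi-r)\big)\Phi_0(r)\,dr\Big|\lesssim\frac{\sqrt t+\varsigma}{t+\varsigma^2}\lesssim t^{-1/2}\;.
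\]
The frozen term is integrated in time by means of
\[
\int_0^1p_{2t}^a(\zeta)\,dt=\frac{-\Eul-\log(|a^{-1/2}\zeta|^2/4)+O(|\zeta|^2)}{4\pi\sqrt{\det a}}\;.
\]
By dominated convergence on both ranges of $t$,
\begin{equation}\label{e:Gfine}
\int_0^\infty e^{-\eps^2t}\Gamma_t^\eps\,dt=\frac{h_\eps(x)\log\varsigma^{-2}}{4\pi\sqrt{\det a(x)}}+\frac{\log\eps^{-2}}{4\pi}+\frac{\mathcal H(x,\xi)}{4\pi}+o(1)\;,
\end{equation}
where $\mathcal H$ is the continuous function, periodic in $x$, given by
\begin{align*}
\mathcal H(x,\xi)={}&-\Eul-\frac{h(x)}{\sqrt{\det a(x)}}\Big(\Eul+\int\log\frac{|a(x)^{-1/2}(\xi-r)|^2}4\,\Phi_0(r)\,dr\Big)\\
&+\int_0^\infty\Big(4\pi\Gamma_t^h(x)-\frac{h(x)\one_{t<1}}{t\sqrt{\det a(x)}}-\frac{\one_{t>1}}t\Big)dt\;.
\end{align*}

Now subtract \eqref{e:Gfine} from \eqref{e:eta}. By \eqref{e:g}, the two divergent terms that depend on $x$ combine to the constant $h_\eps/\fg_\eps=1/\av{\rho^2\fg_\eps}$. Hence
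\[
4\pi w_\eps=-\vartheta-\mathcal H(x,\xi)+o(1)\;.
\]
This gives (ii) with $\theta=\vartheta+\theta_0$, where
\begin{equation}\label{e:theta0}
\theta_0=\Big\langle\rho^2h\int\mathcal H(\cdot,\xi)\Phi_0(\xi)\,d\xi\Big\rangle\;.
\end{equation}
The dual diffusion has the same $a$ and $\rho$, and a smooth centred drift. The same computation thus shows that $w_\eps^*$ is bounded. So (iii) holds uniformly, and Theorem~\ref{thm:criterion} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tri}]
For the covariance \eqref{e:V2}, the function $\frac1{4\pi}\fg_\eps\log\eps^{-2}$ equals $h_{\hat\beta_\eps}$, where
\[
h_{\hat\beta}=\frac{\hat\beta\sigma^2}{1-\mu\hat\beta\sigma^2/\sqrt{\det a}}\;.
\]
On the interval of $\hat\beta$ where the denominator is everywhere positive, $\Xi(\hat\beta)=\av{\rho^2h_{\hat\beta}}$ is smooth and has a positive derivative. It starts from $0$. It diverges at the right endpoint, because there the denominator is $O(|x-x_0|^2)$ near its minimum, and $|x|^{-2}$ is not locally integrable in the plane. So $\hat\beta_c$ exists and is unique. For finite $\hat\vartheta$, Theorem~\ref{thm:fine} applies with $\vartheta=\Xi'(\hat\beta_c)\hat\vartheta$.

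It remains to treat infinite $\vartheta$ in both theorems. Fix nonzero $f,g\ge0$ and $s<t$. Let $Y=Z^\eps_{s,t}(g\otimes f)$, let $m=\lim_\eps\E Y$, and set $\mathcal I=\E[Y\wedge m]$. Adding an independent noise to $W_\eps$ produces a flow whose conditional expectation is the original one. By Jensen's inequality, this decreases $\mathcal I$. In particular, $\mathcal I$ is nonincreasing in the noise strength.

For finite $\vartheta$, $\mathcal I$ converges to the corresponding quantity for $\SHF(\theta)$. As $\theta\to-\infty$, this quantity tends to $m$, because the variance of $\SHF(\theta)$ vanishes by \eqref{e:Rbar} with $n=2$. As $\theta\to+\infty$, it tends to $0$, because $\SHF(\theta)$ converges to zero in probability at fixed times \cite{CT25,BCT25}. By monotonicity, $\mathcal I\to m$ if $\vartheta=-\infty$ and $\mathcal I\to0$ if $\vartheta=+\infty$. These two statements give $Y\to m$ and $Y\to0$ in probability.
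\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:counter}]
Let $\zeta_j$ be the indicator of the union of the balls of radius $L_j$ around the points of a Poisson process. We take these processes independent, with intensities such that $\zeta_j(0)=1$ with probability $\frac12$. Set
\[
\Phi(x,y)=\Phi_0(x-y)\Big(1+\sum_{j\ge1}4^{-j}\zeta_j(x)\zeta_j(y)\Big)\;.
\]
This covariance is stationary and ergodic and satisfies the two-sided bound. We choose the $L_j$ inductively.

Let $\Phi_j^-$ and $\Phi_j^+$ be obtained by replacing the sum over indices $\ge j$ by the constants $\frac134^{-j}$ and $4^{-j}$. Both have a finite range of dependence, and $\bar\Phi_j^-<\bar\Phi_j^+$. Let $\mathcal I$ and $m$ be as in the previous proof. By Corollary~\ref{cor:tri}, there are $\eps_j<\eps_{j-1}/2$ and $\beta_j^*$ with the following property. At $(\eps_j,\beta_j^*)$, with probability at least $1-1/j$ over the medium, one has $\mathcal I\ge m-1/j$ for $\Phi_j^-$ and $\mathcal I\le1/j$ for $\Phi_j^+$. Now choose $L_j$ so large that $\zeta_j$ is constant on $B_{j/\eps_j}$ with probability at least $1-2^{-j}$.

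At $\eps=\eps_j$, the medium outside this ball changes $\mathcal I$ by $o(1)$ as $j\to\infty$, by \eqref{e:exit}. With probability $1-o(1)$, all $\zeta_i$ with $i\ge j$ are constant on the ball. On this event, if $\zeta_j(0)=0$, then $\Phi_j^--\Phi$ is a covariance on the ball. If $\zeta_j(0)=1$, then $\Phi-\Phi_j^+$ is one. Whether $\beta_{\eps_j}\le\beta_j^*$ or not, it follows that $\mathcal I$ is within $o(1)$ of $m$ or of $0$ with probability at least $\frac12-o(1)$. For a stochastic heat flow, however, $Y$ is nonconstant with mean $m$, so that $0<\mathcal I<m$.
\end{proof}

\end{document}
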